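\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\me}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rot}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Splitting of separatrices in families of area-preserving maps that unfold an elliptic resonance of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

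\begin{abstract}
An analytic family of area-preserving maps that passes through a non-degenerate resonance of order $n\ge3$ creates a hyperbolic orbit of period $n$. We determine how its separatrices split, with no hypothesis on a Stokes constant. For $n\ne4$ there are only two possibilities. Either the separatrices coincide for all small values of the parameter, or they intersect transversally for all small values and the homoclinic invariant obeys an exponentially small asymptotic formula. A weaker alternative holds for $n=4$. Polynomial automorphisms always fall in the second case; this covers every resonance of order $n\neq4$ of the elliptic fixed point of the H\'enon map. For generic maps we obtain the asymptotic formula for every $n\ge3$, and we compare the inner and outer splittings of a weak resonance. The proof writes the splitting as a sum over the complex singularities of the separatrix and shows that the coefficients of this sum are Borel summable in the parameter.
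\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Splitting of separatrices near a resonance}

Arnold \cite[Appendix 7]{Arn} conjectured that the separatrices which the normal form predicts near a resonant periodic orbit are in general split. Moutsinas \cite{Mou} proved an asymptotic formula for this splitting at the resonance of order three, provided that a Stokes constant does not vanish. In this paper we treat all orders $n\ge3$ and remove that proviso.

Let $g_\mu$ be a real analytic family of area-preserving maps defined near the origin of $\R^2$, with $g_\mu(0)=0$. Suppose that $g_\mu'(0)$ is conjugate in $SL(2,\R)$ to the rotation by $2\pi\rho(\mu)$, where $\rho(0)=l/n$ is in lowest terms and $n\ge3$. The family unfolds the resonance \emph{generically} if $\rho'(0)\ne0$. We then take $\mu=2\pi(n\rho-l)$ as the parameter.

Let $\Rot$ be the rotation by $2\pi l/n$. From the real coordinates $(q_1,q_2)$ we form $z=(q_1+\ii q_2)/\sqrt2$, $w=(q_1-\ii q_2)/\sqrt2$ and $I=zw$. Formally, $g_\mu$ is conjugate to $\Rot$ composed with the time $1/n$ map of an $\Rot$-invariant Hamiltonian
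\begin{equation}\label{nf}
 H=\mu I+aI^2+b(z^n+w^n)+\dots,\qquad a,b\in\R,
\end{equation}
see \cite{AKN}. The dots stand for the other invariant monomials and for corrections $O(\mu)$ to the coefficients of $I^2$, $z^n$ and $w^n$. The resonance is \emph{non-degenerate} if $b\ne0$ and, in addition, $|a|\ne2|b|$ when $n=4$ and $a\ne0$ when $n\ge5$. The truncated normal form has one of two phase portraits.
\begin{itemize}
\item \emph{Polygon}: $n=3$, or $n=4$ and $|a|<2|b|$. For either sign of $\mu$ there are $n$ saddles, and consecutive saddles are joined by one separatrix.
\item \emph{Island chain}: $n\ge5$, or $n=4$ and $|a|>2|b|$. For $\mu a<0$ there are $n$ saddles, and consecutive saddles are joined by an inner and an outer separatrix.
\end{itemize}
We fix a sign of $\mu$ for which the saddles exist, and ``small $\mu$'' always means small non-zero $\mu$ of that sign. After a rotation by $\pi/n$, if necessary, $\mu b<0$.

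The saddles correspond to a hyperbolic orbit of $g_\mu$ of period $n$. Let $\me^{\eps}>1$ be its multiplier under $G_\mu=g_\mu^n$. We put
\[
 \nu=|\mu|^{1/4},\qquad d=\max(n,4),
\]
so that $\eps$ is of order $\nu^d$. The unstable and stable branches which follow a separatrix have parametrizations $W^-$ and $W^+$, analytic in $\me^{\eps\tau}$ and $\me^{-\eps\tau}$ respectively, with $W^\pm(\tau+1)=G_\mu(W^\pm(\tau))$. A homoclinic orbit is \emph{primary} if it arises from an intersection of these branches on their first passage along the separatrix. Its \emph{Lazutkin invariant} is $\Omega=\omega(\dot W^+,\dot W^-)$, where $\omega$ is the area form. The orbit is transversal exactly when $\Omega\ne0$.

The singularities of the time parametrization of a separatrix that are closest to the real axis lie at height $\alpha/\eps$. For a polygon $\alpha=\pi$. For an island chain
\[
 \alpha_{\rm in}=\tfrac\pi2+\arcsin\sigma,\qquad \alpha_{\rm out}=\tfrac\pi2-\arcsin\sigma .
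\]
Here $\sigma$ is an analytic function of $\nu$, defined in Section \ref{s2}, which satisfies
\begin{equation}\label{sigma}
 \sigma(0)=\sqrt{\frac{4b}{a+2b}}\quad(n=4),\qquad \sigma=(1+o(1))\frac{\eps}{2|\mu|}\quad(n\ge5).
\end{equation}

Our main result is the following.

\begin{theorem}\label{main}
Let $g_\mu$ generically unfold a non-degenerate resonance of order $n=3$ or $n\ge5$. Then exactly one of the following holds.
\begin{enumerate}
\item[(a)] For all small $\mu$, the stable and unstable branches coincide along every separatrix.
\item[(b)] For all small $\mu$, every separatrix splits transversally. More precisely, for each separatrix there are an integer $k\ge1$, constants $C>0$ and $r\in\R$, and a choice of $\alpha'\in\{\alpha,2\pi-\alpha\}$, such that the separatrix gives exactly $2k$ primary homoclinic orbits and their invariants are
\begin{equation}\label{formula}
 \Omega=\pm(C+o(1))\,\eps^{r}\,\me^{-2\pi k\alpha'/\eps}.
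\end{equation}
\end{enumerate}
\end{theorem}

Thus a splitting that is not identically zero is bounded below by $\me^{-\mathrm{const}/\eps}$, and primary tangencies do not accumulate at the resonance. If one separatrix splits along some sequence $\mu\to0$, then $g_\mu$ has a horseshoe for every small $\mu$. Case (a) occurs for integrable families. Through Poincar\'e maps, the theorem applies to resonant periodic orbits of analytic Hamiltonian systems with two degrees of freedom.

For $n=4$ two singularities may contribute equally, and we prove less.

\begin{theorem}\label{four}
Let $g_\mu$ generically unfold a non-degenerate resonance of order four, and suppose that (a) fails. For an island chain, both separatrices split for all small $\mu$, and at least one of them satisfies the conclusion of (b). For a polygon, there are transversal primary homoclinic orbits for all $\mu$ in a set of one-sided Lebesgue density one at $0$.
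\end{theorem}

To describe the typical case, fix a ball around $0\in\C^2$. Let $\mathcal B$ be the Banach space of bounded holomorphic functions on it which are real on $\R^2$ and have zero $2$-jet at $0$. For $S\in\mathcal B$, let $g^S$ be $\Rot$ composed with the germ $(q_1,q_2)\mapsto(q_1',q_2')$ generated by $q_1q_2'+S(q_1,q_2')$. Every resonant germ has this form, for some ball, after a linear change of coordinates.

\begin{theorem}\label{generic}
For every $l/n$ with $n\ge3$ there is an open and dense set of $S\in\mathcal B$ with the following property. In every generic unfolding of $g^S$, and for all small $\mu$, each separatrix gives exactly two primary homoclinic orbits, and both are transversal. Except for the polygon of order four, \eqref{formula} holds with $k=1$ and $\alpha'=\alpha$. In particular,
\begin{equation}\label{ratio}
 \log\left|\frac{\Omega_{\rm out}}{\Omega_{\rm in}}\right|=\frac{2\pi+o(1)}{|\mu|}\qquad\text{for all }n\ge5 .
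\end{equation}
For the polygon of order four there are $\beta\in\R$ and $C,C'\in\C\setminus\{0\}$ with $|C|\ne|C'|$ such that
\[
 \Omega=\pm\left(\bigl|C+C'\eps^{\ii\beta}\me^{4\pi\ii\varkappa/\eps}\bigr|+o(1)\right)\me^{-2\pi^2/\eps},\qquad \cosh\varkappa=\sigma .
\]
\end{theorem}

Theorem \ref{main} also settles concrete families without any numerical computation.

\begin{corollary}\label{entire}
If every $g_\mu$ extends to a holomorphic automorphism of $\C^2$, then (a) is impossible. For the H\'enon map
\[
 (q_1,q_2)\mapsto\bigl(q_2,\,-q_1+2\cos(2\pi\rho)\,q_2+q_2^2\bigr),
\]
conclusion (b) holds at every $\rho=l/n$ with $n=3$ or $n\ge5$.
\end{corollary}

We obtain the leading term of $\Omega$ only, whereas \cite{Mou} gives all orders in the case it covers. Degenerate resonances and the parabolic cases $n=1,2$ are not considered.

\subsection{Historical remarks}

\subsubsection{Splitting of separatrices in area-preserving maps}

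Zehnder \cite{Zeh} showed that transversal homoclinic points accumulate at a generic elliptic point. That result gives no information on a prescribed family. For analytic maps close to the identity, Fontich and Sim\'o \cite{FS} proved exponentially small upper bounds. Lazutkin \cite{Laz} found the asymptotic formula for the standard map, and Gelfreich \cite{Gel99} completed its proof. For recent work on generalized standard maps see \cite{BGM}.

Formulae for the resonances of orders $1$, $2$ and $3$ were announced in \cite{Gel02}. These cases are studied in \cite{GB}, \cite{GG} and \cite{Mou} respectively. Such formulae give a lower bound once a Stokes constant is known to be non-zero, which requires a separate argument, as in \cite{GS}. Sim\'o and Vieiro \cite{SV} investigated weak resonances. Under hypotheses on the form of the splitting they found that the outer splitting exceeds the inner one, and they confirmed this numerically. Formula \eqref{ratio} proves it for generic maps. We know of no earlier proof of an asymptotic formula for $n\ge4$.

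\subsubsection{Origin of the methods}

Following Poincar\'e and Sauzin \cite{Sau}, we treat invariant curves as solutions of a Hamilton--Jacobi equation and use that the difference of two solutions is constant along characteristics. Christopher and Rousseau \cite{CR} used the Ramis--Sibuya theorem to show that the invariants of an unfolded one-dimensional parabolic point are summable in the parameter; see also Rib\'on \cite{Rib}. Section \ref{s4} carries this idea over to separatrices. Normalizing modulo a power of the ideal of the fixed points also comes from that theory. Generic non-vanishing is deduced from analytic dependence and an example, as in Gaiv\~ao \cite{Gai}.

\subsection{Notation and outline of the proof}

We write $Z=(z,w)$ and $\T=\R/\Z$. Hamiltonian vector fields satisfy $\omega(X_H,\cdot)=\dd H$, with the sign of $\omega$ chosen so that $I$ generates the positive rotation. A \emph{unit} is an analytic germ that does not vanish at the origin. The parameter $\nu$ may be complex, with $\mu=\pm\nu^4$. The letters $C,c$ denote positive constants independent of $\nu$. We shall fix a slope $L$, then take a radius $\Lambda$ large, and finally take $\nu$ small.

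In Section \ref{s2} we suspend the map and describe the complex separatrix of its normal form, which has a periodic array of singularities. In Section \ref{s3} we attach an invariant curve to every steep path that avoids the singularities. The curves that pass to the left and to the right of one singularity differ by a Fourier series with coefficients $\theta_k(\nu)$.

The key step is Section \ref{s4}. Tilting the paths continues $\theta_k$ to sectors of opening larger than $\pi/d$, and different continuations are exponentially close. Hence each $\theta_k$ is either identically zero or asymptotic to a non-zero monomial. In Section \ref{s5} we write the splitting as a sum over the singularities and prove Theorems \ref{main} and \ref{four}. Section \ref{s6} proves Theorem \ref{generic} and Corollary \ref{entire}.

\section{The normal form and its separatrix}\label{s2}

\subsection{Suspension}\label{susp}

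We may assume that $g_0'(0)=\Rot$. A function $K(Z,t)$ is \emph{symmetric} if $K(Z,t+1/n)=K(\Rot Z,t)$. It is then $1$-periodic in $t$, and its time average is $\Rot$-invariant. A real symmetric Hamiltonian $K=O(|Z|^2)$, holomorphic in $Z$ and with flow $\Phi^t$, \emph{suspends} $g$ if $g=\Rot\circ\Phi^{1/n}$. In that case $\Phi^1=g^n$.

Suppose that $K$ suspends $g$, and that $\tilde g$ fixes $0$ and is close to $g$ near $0$. Multiply the non-trivial part of the generating function of $g^{-1}\circ\tilde g$ by a smooth function of $t\in[0,1/n]$ that equals $0$ near $t=0$ and $1$ near $t=1/n$. This gives an isotopy $\Psi^t$. The Hamiltonian of $\Phi^t\circ\Psi^t$, extended by symmetry, suspends $\tilde g$. It depends analytically on $\tilde g$ and equals $K$ when $\tilde g=g$.

Starting with $K=0$ and $g=\Rot$, we get a suspension $K^0=O(|Z|^3)$ of $g_0$. Put $N=14n+3$. Finitely many averaging steps, with symmetric polynomial generators of zero mean, make $K^0$ independent of $t$ up to degree $2N$. After a rotation its average has the form \eqref{nf} with $\mu=0$. We call any smooth suspension with these properties \emph{prepared}. By the previous paragraph, a prepared suspension of $g_0$ extends to a suspension $K(Z,t,\mu)$ of any unfolding of $g_0$.

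\subsection{The critical level of the normal form}

Let $X=z^n+w^n$ and $Y=(z^n-w^n)/\ii$. The map $Z\mapsto(I,X,Y)$ identifies $\C^2/\Rot$ with the surface $X^2+Y^2=4I^n$. It is a covering away from the origin.

\begin{lemma}\label{level}
Let $H=\cH(I,X,Y,\nu)$ be real analytic, with quadratic part $\mu I$, and suppose that $H|_{\nu=0}$ is non-degenerate of the form \eqref{nf}. Then $H$ has an $\Rot$-orbit of critical points, real for real $\nu$. The values of $z^n$, $w^n$, $I=I_s$ and $H=E_s$ on it are analytic in $\nu$ and vanish only at $\nu=0$.

There is a real analytic function $y(I,Y,\nu)$ such that $x=I-I_s$ and $y$ are coordinates on the surface $\cH=E_s$. In these coordinates the level curve and the flow on it are given by
\begin{equation}\label{curve}
 y^2=x^2Q(x),\qquad \dot x=U(x,y,\nu)\,y,\qquad U(0,0,\nu)=1,
\end{equation}
where $Q(x)=\eps^2(1-x/x_1)(1-x/x_2)$ and the last factor is absent if $n=3$. The function $\eps/\nu^d$ is a positive unit. If $n=3$, then $x_1/\nu^8$ is a real unit. If $n\ge4$, then $x_1/\nu^n$, $x_2/\nu^n$ and $(x_2-x_1)/\nu^n$ are real units, and
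\[
 \sigma=\frac{x_2+x_1}{x_2-x_1}
\]
satisfies \eqref{sigma}. For $\nu>0$ we have $-I_s<x_1<0$, and $x_2>0$ exactly for island chains.
\end{lemma}

\begin{proof}
Let $A(I)=\cH(I,0,0,\nu)$. At the origin $\cH_X=b$ and $\cH_Y=0$. On $\cH=E$ we can therefore express $X$ through $(I,Y,E,\nu)$, and its value $X_0$ at $Y=0$ is $E-A$ times a unit. As a function of $Y$, the sum $X^2+Y^2$ has a non-degenerate critical point. Both $X$ and $Y$ vanish at this point when $X_0=0$, so the critical value is divisible by $X_0^2$. The Morse lemma with parameters gives
\[
 X^2+Y^2=B^{-2}\bigl(y^2+(E-A)^2\bigr),
\]
where $B=B(I,E,\nu)$, and $B=\partial_Yy=b$ at the origin. The level curve is $y^2=P:=4B^2I^n-(E-A)^2$. Moreover
\[
 \dot I=n(Y\cH_X-X\cH_Y)=\tfrac n2\,\cH_X\,\partial_Y(X^2+Y^2),
\]
which is $y$ times a unit with value $n$ at the origin.

Write $P=\mathcal E\,(4BI^{n/2}-\mathcal E)$ with $\mathcal E=A+2BI^{n/2}-E$. We look for a double zero $I_s=\varrho^2$ of $\mathcal E$. After eliminating $E$, the equation is $\mu+(3b+\dots)\varrho=0$ for $n=3$, $\mu+(2a+4b+\dots)\varrho^2=0$ for $n=4$, and $\mu+(2a+\dots)\varrho^2=0$ for $n\ge5$. It has a solution $\varrho$ equal to a positive unit times $\nu^4$ if $n=3$, and times $\nu^2$ otherwise. This is a singular point of the level curve, so it gives an orbit of critical points. Also $E_s$ is a unit times $\varrho^{\min(n,4)}$. We note for later use that the solution depends analytically on any further parameters in $H$.

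Now set $E=E_s$. At $\nu=0$ the function $P$ has a zero of order $\min(n,4)$. Its other small zeros are found by rescaling $x$, and they are simple.

If $n=3$, then to leading order $P=b^2x^2(4x+3\varrho^2)$, so $x_1\sim-3\varrho^2/4$.

If $n=4$, then to leading order $P=(a+2b)x^2\bigl(4b(\varrho^2+x)^2-(a+2b)x^2\bigr)$. Hence $x_{1,2}\sim-\varrho^2/(1\pm\kappa)$, where $\kappa^2=(a+2b)/(4b)$ is positive and different from $1$. This gives $\sigma(0)=1/\kappa$.

If $n\ge5$, then $\mathcal E'''=O(1+\varrho^{n-6})=o(\varrho^{-2})$ for $|x|\le\varrho^2/2$. So $\mathcal E=a'x^2(1+o(x/\varrho^2))$ with $a'\to a$. The zeros of $4BI^{n/2}-\mathcal E$ satisfy
\[
 x^2=x_0^2\Bigl(1+\bigl(\tfrac n2+o(1)\bigr)\frac{x}{\varrho^2}\Bigr),\qquad x_0^2=\frac{4B(I_s)\varrho^n}{a'} .
\]
Therefore $1/x_{1,2}=\mp1/x_0-(n+o(1))/(4\varrho^2)$, and $\sigma\sim nx_0/(4\varrho^2)$.

By the Weierstrass preparation theorem, multiplying $y$ by a unit brings the equations to the form \eqref{curve}, with $\eps^2\sim n^2P''(I_s)/2$. For $n\ge5$ this gives $\eps\sim n|a|x_0$. Since $\varrho^2\sim|\mu|/(2|a|)$, we obtain \eqref{sigma}.
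\end{proof}

We put $\sigma=1$ if $n=3$. The curve \eqref{curve} is parametrized by
\begin{equation}\label{x}
 x(s)=\frac{x_1(1+\sigma)}{\sigma+\cosh\eps s},\qquad y(s)=x'(s),
\end{equation}
and the time $u$ of the flow is given by $\dd u=\dd s/U$. Thus $\eps$ is the exponent of the saddle. Real values of $s$ give the side of the polygon or the inner separatrix. For the outer separatrix we translate $s$ by $\pi\ii/\eps$, which replaces $(x_1,\sigma)$ by $(x_2,-\sigma)$.

The \emph{poles} are the points $\zeta/\eps$ where \eqref{x} is singular. Modulo $2\pi\ii$, the numbers $\zeta$ form one \emph{class} if $n=3$ and two classes if $n\ge4$. Their lowest representatives in the upper half-plane are
\begin{equation}\label{poles}
\begin{array}{ll}
 \zeta_1=\pi\ii & \text{for } n=3,\\
 \zeta_1=\ii\alpha,\quad \zeta_2=\ii(2\pi-\alpha) & \text{for an island chain},\\
 \zeta_1=\pi\ii+\varkappa,\quad\zeta_2=\pi\ii-\varkappa & \text{for the polygon of order four}.
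\end{array}
\end{equation}
They are analytic in $\nu$. Let $\operatorname{dist}(s)$ be the distance to the poles, and let $\mathcal S=\{\operatorname{dist}(s)>\Lambda\}$. For small complex $\nu$ and $s\in\mathcal S$, formula \eqref{x} gives
\begin{equation}\label{xbound}
 0<|x|\le\frac{C}{\operatorname{dist}(s)},\qquad \Bigl|\frac{x'}{x}\Bigr|\le C\Bigl(|\eps|+\frac1{\operatorname{dist}(s)}\Bigr).
\end{equation}
If $n=3$, then even $|x|\le C\operatorname{dist}(s)^{-2}$. Where $\operatorname{dist}(s)\ge c/|\eps|$ we have
\begin{equation}\label{xfar}
 |x|\le C|\eps|\,\me^{-|\re\eps s|}.
\end{equation}

In the variable $\tau=s-\zeta/\eps$ centred at a pole, $1/x$ is a combination of $\eps^{-1}\sinh\eps\tau$ and $\eps^{-2}(\cosh\eps\tau-1)$ with coefficients analytic in $\nu$. In this variable everything extends to $\nu=0$. There $\mathcal S=\{|\tau|>\Lambda\}$, and $x$ is a non-zero multiple of $\tau^{-1}$, or of $\tau^{-2}$ if $n=3$.

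We denote by $\gamma(s)\in\C^2$ a lift of $(x(s),y(s))$. The curve avoids the origin, so there are locally $n$ lifts, permuted by $\Rot$. Both $\gamma$ and $u$ may be multivalued on $\mathcal S$. We use them only on simply connected sets.

\subsection{Normal form at the saddle points}

\begin{lemma}\label{prep}
There is a canonical change of variables, generated by a real symmetric function, analytic in $\nu$ and equal to the identity at $\nu=0$, after which
\[
 K=H(Z,\nu)+R(Z,t,\nu).
\]
Here $H$ is as in Lemma \ref{level}, and
\[
 R=(z^n-\xi)^{14}R_1+(w^n-\xi')^{14}R_2,
\]
where $(\xi,\xi')$ is the value of $(z^n,w^n)$ at the saddles of $H$. The functions $R_1,R_2$ are holomorphic in $(Z,\nu)$ near $0$, with values in $C^2(\T)$.
\end{lemma}

\begin{proof}
We first regard $\xi,\xi'$ as small independent parameters. Let $\Pi$ be the remainder of Weierstrass division by $z^3(z^n-\xi)^{14}$ and $w^3(w^n-\xi')^{14}$. It is a polynomial of degree less than $N$ in each variable. The operator $\Pi$ commutes with $\Rot$ and preserves $2$-jets.

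Let $\mathcal X^j$ be the space of symmetric $C^j$ functions of $t$, of zero mean, whose values are such polynomials without constant or linear terms. For small $F\in\mathcal X^3$, let $K^F$ be the Hamiltonian obtained from $K$ by the time-one map of $F(\cdot,t)$. The oscillating part of $\Pi K^F$ is a holomorphic function of $(F,\mu,\xi,\xi')$ with values in $\mathcal X^2$. It vanishes at the origin because $K^0$ is prepared.

Up to signs, its derivative in $F$ at the origin is $\partial_tF$ plus the oscillating part of $\Pi\{K^0,F\}$. The operator $\partial_t:\mathcal X^3\to\mathcal X^2$ is invertible, and the second term raises the degree, since $K^0=O(|Z|^3)$. So the derivative is invertible. The implicit function theorem gives $F(\mu,\xi,\xi')$ for which the oscillating part $R$ of $K^F$ satisfies $\Pi R=0$.

Let $H$ be the average of $K^F$. The quadratic part of $K^F$ is autonomous and $\Rot$-invariant, and the multipliers show that it is $\mu I$. By the proof of Lemma \ref{level}, the value of $(z^n,w^n)$ at the saddles is an analytic function of $(\nu,\xi,\xi')$ which vanishes for $\nu=0$. We equate it to $(\xi,\xi')$ and apply the implicit function theorem again. Reality follows from uniqueness.
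\end{proof}

The saddles of $H$ now form a periodic orbit of $g_\mu$ whose multiplier is exactly $\me^\eps$.

\subsection{Coordinates near the complex separatrix}

\begin{lemma}\label{coord}
There are local canonical coordinates $(u,p)$, defined for $s\in\mathcal S$ and $|p|\le|x(s)|^{12}$, in which $Z=\gamma(s)+O(|x|^7)$, the curve $\gamma$ is $p=0$, and
\begin{equation}\label{N}
 K=E_s+p+\cN(s,p,t),\qquad |\partial_t^j\cN|\le C|x|^{14}\quad(j=0,1,2).
\end{equation}
The constant does not depend on $\Lambda$. The contribution of $H$ to $\cN$ vanishes to second order at $p=0$. The construction commutes with $\Rot$ and with complex conjugation.
\end{lemma}

\begin{proof}
Put $\eta=\nu^n$, or $\eta=\nu^8$ if $n=3$. Then $xQ$ and $2Q+xQ'$ are binary forms in $(x,\eta)$, of degrees at most $3$ and $2$, with coefficients analytic in $\nu$. Their resultant is a unit, because the $x_j/\eta$ are distinct and non-zero at $\nu=0$. Hence $x^4$ lies in the ideal they generate. With $P=x^2Q$ it follows that $x^5=A_1P+A_2P'$ for some real analytic $A_1(x,\nu)$ and $A_2(x,\nu)$.

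On the curve, $\dd H(X_x)=-Uy$ and $\dd H(X_y)=-UP'/2$. So the bounded holomorphic vector field
\[
 V=-U^{-1}(A_1yX_x+2A_2X_y)
\]
satisfies $\dd H(V)=x^5$ there. We put $Z=\gamma+vV(\gamma)$. Then $\omega=(x^5+v\,\omega(\partial_uV,V))\,\dd u\wedge\dd v$, which equals $\dd u\wedge\dd p$ for
\[
 p=x^5v+\tfrac12v^2\,\omega(\partial_uV,V).
\]
Since $|x|\le C/\Lambda$, for $|p|\le|x|^{12}$ this equation has a holomorphic solution with $|v|\le2|x|^7$. We get $H-E_s=x^5v+O(v^2)=p+O(v^2)$.

On the curve, $z^n$ and $w^n$ are analytic functions of $(x,y,\nu)$, and $y=O(x)$. Hence $z^n-\xi$ and $w^n-\xi'$ are $O(x)$, both at $\gamma$ and at $Z$. Lemma \ref{prep} now gives the bound for $R$.
\end{proof}

\section{Invariant curves over steep paths}\label{s3}

\subsection{A linear equation in a channel}

A \emph{steep path} is a graph $\re s=\phi(\im s)$, where $\phi:\R\to\R$ is piecewise linear with slopes in $[-L,L]$. We write $\Gamma\vee\Gamma'$ for the graph of the maximum of two such functions. If $\Gamma$ lies weakly to the left of $\Gamma'$, we write $[\Gamma,\Gamma']$ for the closed region between them. This region is a \emph{channel} if it is contained in $\mathcal S$. A single steep path in $\mathcal S$ is a channel. A \emph{half-channel} is defined in the same way from two steep half-paths that descend from a common \emph{vertex}.

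On each of these sets we fix branches of $\gamma$ and $u$. Whenever two sets are compared, the branches are understood to agree on the common part under consideration. Since $U=1+O(1/\Lambda)$, along an ascending steep path we have
\[
 \dd\im u\ge c_0|\dd s|,\qquad |\dd u|\le2|\dd s|,\qquad c_0=\tfrac12(1+L^2)^{-1/2}.
\]

We consider functions $F=\sum_kF_k(s)\me^{2\pi\ii kt}$ whose coefficients are continuous on the channel or half-channel and holomorphic in its interior. For a positive weight $\varpi$ we put
\[
 \|F\|_\varpi=\sum_k\sup|F_k/\varpi| .
\]
Then $\|FF'\|_{\varpi\varpi'}\le\|F\|_\varpi\|F'\|_{\varpi'}$. We define an operator $T$ by $(TF)_0=-F_0$ and
\begin{equation}\label{T}
 (TF)_k=-F_k-2\pi\ii k\,S_k,\qquad S_k(s)=\int_s\me^{2\pi\ii k(u'-u)}F_k\,\dd u'\qquad(k\ne0).
\end{equation}
The integral follows a steep path in the set, starting at $s$. For $k<0$ it descends to infinity. For $k>0$ it ascends to infinity, or to the vertex in a half-channel.

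\begin{lemma}\label{linear}
Let $\varpi$ be bounded, with $|\dd\log\varpi|\le\pi c_0|\dd s|$ along steep paths. Then $\|TF\|_\varpi\le(1+4/c_0)\|F\|_\varpi$, and the form $TF\,\dd u-(TF+F)\,\dd t$ is exact.
\end{lemma}

\begin{proof}
At arc length $\ell$ from $s$, the kernel has modulus at most $\me^{-2\pi|k|c_0\ell}$. Two steep paths separate at most linearly, so by Cauchy's theorem $S_k$ does not depend on the path. The bound follows from
\[
 4\pi|k|\int_0^\infty\me^{-\pi c_0(2|k|-1)\ell}\,\dd\ell\le4/c_0 .
\]
With $S_0=-\int F_0\,\dd u$, the function $\sum_kS_k\me^{2\pi\ii kt}$ is a primitive of the form.
\end{proof}

We take $\Lambda$ so large, and $\nu$ so small, that $14|x'/x|\le c_1:=\pi c_0/2$ on $\mathcal S$. This is possible by \eqref{xbound}.

\subsection{Existence and locality}

\begin{lemma}\label{exist}
On every channel the equation $h=T\cN(\cdot,h,\cdot)$ has a unique solution with $\|h\|_{|x|^{12}}\le1/2$. It has the following properties.
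\begin{enumerate}
\item[(i)] The form $h\,\dd u-(h+\cN(s,h,t))\,\dd t$ is exact. In particular, over the interior of the channel the flow is tangent to the graph $p=h(s,t)$.
\item[(ii)] The restriction of $h$ to a smaller channel is the solution for that channel.
\item[(iii)] On a fixed channel, $h$ is continuous or holomorphic in any parameter in which the data are so, with uniform bounds.
\item[(iv)] Let two steep paths share a compact arc $J$, and let $\ell(s)$ be the distance along $J$ to its ends. Then the corresponding solutions satisfy $\|h-\tilde h\|_{|x|^{12}\me^{-c_1\ell}}\le C$ on $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{N} and Cauchy's estimates, $\cN=x^{14}\sum_{j\ge0}M_j(s,t)(p/x^{12})^j$ with $\|M_j\|_1\le C$. For $h,\tilde h$ in the ball we therefore have $\|\cN(h)\|_{|x|^{14}}\le C$ and
\begin{equation}\label{D}
 \cN(h)-\cN(\tilde h)=D\,(h-\tilde h),\qquad \|D\|_{|x|^2}\le C,
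\end{equation}
where $D$ is the mean of $\partial_p\cN$ on the segment from $\tilde h$ to $h$. As $|x|\le C/\Lambda$, the map $T\cN$ is a contraction of the ball with constant $O(\Lambda^{-2})$.

Property (i) is the Hamilton--Jacobi equation and follows from Lemma \ref{linear}. Property (ii) follows from uniqueness. For (iii), we include the parameter in the suprema that define the norm.

For (iv), cut the integrals \eqref{T} at the ends of $J$, and call the resulting operator $T_J$. Then
\[
 h-\tilde h=T_J\bigl(D(h-\tilde h)\bigr)+\text{tails}.
\]
The estimate of Lemma \ref{linear}, with the integral starting at $\ell(s)$, shows that the tails have bounded norm for the weight $|x|^{12}\me^{-c_1\ell}$. This weight satisfies the hypothesis of that lemma. So the first term is $O(\Lambda^{-2})$ times the norm of $h-\tilde h$, and it can be absorbed.
\end{proof}

\subsection{The difference of two invariant curves}

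Let $h^l$ and $h^r$ be the solutions on two channels which both contain a half-channel $\mathcal D$ with vertex $s_*$. Let $D$ be given by \eqref{D} for this pair. On $\mathcal D$ the linear equation
\begin{equation}\label{f}
 f=T\bigl(D(1+f)\bigr)
\end{equation}
has a unique solution of finite norm, and $\|f\|_{|x|^2}\le C$. Let $\chi$ be the primitive of $f\,\dd u-(f+D(1+f))\,\dd t$ that has zero mean at $s_*$. We put
\[
 \psi=u-u(s_*)-t+\chi .
\]
The mean of $\chi$ is $\int_{s_*}^sf_0\,\dd u$, and its oscillating part is $O(|x|^2)$.

\begin{lemma}\label{diff}
At all points of $\mathcal D\times\T$ with $\im\psi\le-2$,
\begin{equation}\label{series}
 h^l-h^r=(1+f)\sum_{k\ge1}\theta_k\,\me^{-2\pi\ii k\psi},
\end{equation}
where
\begin{equation}\label{theta}
 \theta_k=\int_0^1(h^l-h^r)(1+D)\,\me^{2\pi\ii k\psi}\Big|_{s=s_*}\dd t,\qquad|\theta_k|\le C\me^{2\pi k}.
\end{equation}
\end{lemma}

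\begin{proof}
By Lemma \ref{exist}(i) there is a function $\Delta$ on $\mathcal D\times\T$ such that
\[
 \dd\Delta=(h^l-h^r)\bigl(\dd u-(1+D)\dd t\bigr).
\]
We also have $\dd\psi=(1+f)\bigl(\dd u-(1+D)\dd t\bigr)$. Hence $\dd\Delta=(h^l-h^r)(1+f)^{-1}\dd\psi$.

Let $\Gamma\subset\mathcal D$ be a steep half-path from $s_*$ through the given point. The function $u-u(s_*)-t$ is a bi-Lipschitz map of $\Gamma\times\T$ onto the lower half of the cylinder $\C/\Z$. The Lipschitz constant of $\chi$ is $O(\Lambda^{-2})$. So $\psi$ is a bi-Lipschitz map of $\Gamma\times\T$ onto the part of the cylinder below the curve $\psi(s_*,\T)$, and this curve lies in $|\im\psi|\le1$.

Write $\Delta=\Theta\circ\psi$ on $\Gamma\times\T$. The function $\Theta$ is Lipschitz and satisfies the Cauchy--Riemann equation almost everywhere, so it is holomorphic. It is periodic, and its derivative $(h^l-h^r)/(1+f)$ is bounded. Therefore $\Theta'$ contains only the harmonics $\me^{-2\pi\ii k\psi}$ with $k\ge1$. Computing the coefficients on the boundary curve gives \eqref{theta}, which does not involve $\Gamma$.
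\end{proof}

\section{Stokes phenomenon for complex values of the parameter}\label{s4}

We use the following classical theorems; see \cite{LR}.

\begin{theorem}[Ramis--Sibuya, Watson]\label{RS}
Let finitely many open sectors $\Sigma_m$ cover a punctured neighbourhood of $0\in\C$. Let $F_m$ be bounded and holomorphic on $\Sigma_m$, with $F_m-F_{m'}=O(\exp(-c|\nu|^{-d}))$ on all overlaps. Then on proper subsectors the $F_m$ have a common asymptotic power series, of Gevrey order $1/d$. If this series is zero, then $F_m\equiv0$ on every $\Sigma_m$ of opening larger than $\pi/d$.
\end{theorem}

Fix $\vartheta\in(0,\pi/2)$. For the polygon of order four we require $\varkappa(0)\tan\vartheta<\pi$. By \eqref{poles}, at $\nu=0$ none of the numbers $\zeta$ lies in the double wedge $|\im\zeta|\le|\re\zeta|\tan\vartheta$, and no difference of two of them is parallel to $\me^{\pm\ii\vartheta}$. Choose $0<\delta<\vartheta/3$ such that, for all small complex $\nu$, these differences make an angle of at least $3\delta$ with both lines $\me^{\pm\ii\vartheta}\R$. We set $L=\cot\delta$.

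Fix a pole and use the variable $\tau$ centred at it. For $\varphi\in(\delta,\pi-\delta)$ and $\ell\ge0$, let $\Gamma^l(\varphi,\ell)$ be the broken line with vertices
\[
 -\ii(2\Lambda+\ell),\quad-2\ii\Lambda,\quad-2\Lambda,\quad2\ii\Lambda,\quad\ii(2\Lambda+\ell),
\]
continued downwards and upwards by rays parallel to $\me^{\ii\varphi}$. Let $\Gamma^r(\varphi,\ell)$ be the same line with the middle vertex at $+2\Lambda$. The two paths pass on opposite sides of the pole. They share the half-path below $\tau_*=-2\ii\Lambda$.

The $n$ lifts $\gamma(\tau_*)$ are holomorphic in $\nu$ in a full neighbourhood of $0$, and we choose one of them. Whenever both paths lie in $\mathcal S$, Lemma \ref{diff} defines numbers $\theta_k(\nu;\varphi,\ell)$. Another choice of lift shifts $t$ by a multiple of $1/n$ and multiplies them by roots of unity. Apart from this choice, they depend only on the class of the pole.

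\begin{proposition}\label{index}
Each class of poles has an \emph{index} $k_*\in\{1,2,\dots,\infty\}$ with the following property. For all small $\nu>0$ and for $\varphi\in\{\vartheta,\pi-\vartheta\}$,
\[
 \theta_k(\nu;\varphi,0)=0\qquad\text{for all }k<k_* .
\]
If $k_*<\infty$, there are $c_*\ne0$ and an integer $m_*\ge0$ such that $\theta_{k_*}(\nu;\varphi,0)=(c_*+o(1))\nu^{m_*}$ for both values of $\varphi$.
\end{proposition}

\begin{proof}
For $\vartheta'\in\{\vartheta,\pi-\vartheta\}$ and $m=0,\dots,2d-1$, consider the sector
\[
 \Sigma=\{0<|\nu|<\nu_0:\ -\delta/2<\vartheta'-d\arg\nu-m\pi<\pi+\delta/2\}.
\]
These sectors have opening $(\pi+\delta)/d$ and cover a punctured disc. We call $\varphi\in(\delta,\pi-\delta)$ admissible for $\nu\in\Sigma$ if
\[
 |\varphi+\arg\eps+m\pi-\vartheta'|<2\delta .
\]
Since $\arg\eps=d\arg\nu+o(1)$, the admissible angles form a non-empty open interval.

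By the choice of $\delta$, there is $c>0$ such that all other poles are at distance at least $3c/|\eps|$ from the union of the admissible lines $\me^{\ii\varphi}\R$. Hence any two paths $\Gamma^l(\varphi,\ell)$ with $\varphi$ admissible and $\ell\le c/|\eps|$ lie in a common channel. The same is true for the paths $\Gamma^r$, and the lower halves lie in a common half-channel. By Lemma \ref{exist}(ii) and uniqueness in \eqref{f}, the number $\theta_k(\nu;\varphi,\ell)$ is the same for all these $(\varphi,\ell)$. We call it $\theta_k^\Sigma(\nu)$. It is bounded by \eqref{theta}. Locally in $\nu$ the paths can be kept fixed, so it is holomorphic in $\Sigma$.

Let $\nu\in\Sigma\cap\Sigma'$, and take $\ell=c/|\eps|$ for both sectors. The corresponding paths coincide on arcs that extend for a length $\ell$ on both sides of $\tau_*$. Lemma \ref{exist}(iv) applies on these arcs to $h^l$ and to $h^r$. Consequently, on the lower arc the two functions $D$ differ by a function of bounded norm for the weight $\exp(-c_1\cdot\text{distance to the lower end})$. The proof of Lemma \ref{exist}(iv), applied to \eqref{f}, gives the same estimate for $f$. The function $\chi(\tau_*,\cdot)$ is determined by the values of $f$ and $D$ at $\tau_*$. So \eqref{theta} yields
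\[
 |\theta_k^\Sigma-\theta_k^{\Sigma'}|\le C_k\,\me^{-c_1c/|\eps|}.
\]

By Theorem \ref{RS}, for each $k$ the functions $\theta_k^\Sigma$ have a common asymptotic series, and they vanish identically if that series is zero. The radius $\nu_0$ does not depend on $k$. Let $k_*$ be the first $k$ for which the series is not zero, or $\infty$ if there is none. It remains to note that positive $\nu$ lie inside the sector with $m=0$, where $\varphi=\vartheta'$ is admissible.
\end{proof}

\section{Asymptotic formula for the separatrix splitting}\label{s5}

In this section $\nu>0$. We fix a separatrix, parametrized by real $s$, choose a real lift $\gamma(0)$, and set $u(0)=0$.

\subsection{A sum over the singularities}

Let $s_0=4/\sin\vartheta$, and let $\Gamma_*$ be the steep path $\re s=s_0-|\im s|\cot\vartheta$. The wedge $\mathcal W$ to its left contains the disc $|s|\le4$ and stays at distance at least $c/\eps$ from the poles. It is an increasing union of channels, so it carries a solution $h^-$. In the same way $-\mathcal W$ carries a solution $h^+$.

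By uniqueness, $h^\pm$ are real for real $s$. On their graphs $\dot u=1+\partial_p\cN=1+O(x^2)$. Real orbits on the graph of $h^-$ therefore tend to the saddle $\gamma(-\infty)$ in backward time, and those on the graph of $h^+$ tend to $\gamma(+\infty)$ in forward time. Thus at $t=0$ the two graphs are the unstable and stable branches. The primary homoclinic points are the real zeros of $(h^--h^+)(\cdot,0)$.

\begin{proposition}\label{sum}
Let $k_j$ be the index of the class of $\zeta_j$ in \eqref{poles}, where $j=1$ if $n=3$ and $j=1,2$ otherwise. If all indices are infinite, then $h^-=h^+$ for all small $\nu$. Otherwise, uniformly for $|s|\le3$,
\begin{equation}\label{split}
 (h^--h^+)(s,0)=\sum_{j}\bigl(a_j\me^{-2\pi\ii k_js}+\bar a_j\me^{2\pi\ii k_js}\bigr)+o\Bigl(\sum_j|a_j|\Bigr).
\end{equation}
The sums run over the classes of finite index, and
\begin{equation}\label{aj}
 a_j=(C_j+o(1))\,\eps^{r_j}\,\me^{2\pi\ii k_j\zeta_j/\eps}
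\end{equation}
with constants $C_j\in\C\setminus\{0\}$ and $r_j\in\C$.
\end{proposition}

\begin{proof}
\emph{Step 1: crossing the poles one at a time.}
Number all poles $s_1,s_2,\dots$ of the upper half-plane so that $\im(\me^{-\ii\vartheta}s_j)$ increases. The list begins with the points $\zeta_j/\eps$ of \eqref{poles}. The first of these imaginary parts, and the gaps between consecutive ones, are at least $c/\eps$. The remaining poles are the points $-s_j$.

Let $\Gamma_j^l$ and $\Gamma_j^r$ be the paths of Section \ref{s4} at $s_j$, with $\varphi=\vartheta$ and $\ell=0$. Let $\Gamma_j$ be their common lower ray. We define
\[
 \mathcal C_0=[\Gamma_1^r,\ s_0+\me^{\ii\vartheta}\R],\qquad
 \mathcal C_j=[\Gamma_{j+1}^r,\ \Gamma_j^l\vee\Gamma_*],\qquad
 \mathcal D_j=[\Gamma_j,\ \Gamma_j\vee\Gamma_*]\qquad(j\ge1).
\]
Each $\mathcal C_j$ is the union of a strip between consecutive poles and a part of $\mathcal W$, so it is a channel. The half-channel $\mathcal D_j$ lies in $\mathcal C_j\cap\mathcal C_{j-1}$. All these sets contain the disc $|s|\le4$, and we continue $\gamma$ and $u$ from there.

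Let $h_j$ be the solution on $\mathcal C_j$. Let $\Gamma$ be the horizontal translate of $\Gamma_*$ through a point of the disc. The path $\Gamma\vee\Gamma^r_{j+1}$ lies in $\mathcal C_j$, and it coincides with $\Gamma$ on arcs which exhaust $\Gamma$ as $j\to\infty$. By Lemma \ref{exist}(iv), $h_j\to h^-$ on the disc. Hence
\begin{equation}\label{tele}
 h^--h_0=\sum_{j\ge1}(h_j-h_{j-1}).
\end{equation}
We have $\Gamma_j^l\subset\mathcal C_j$ and $\Gamma_j^r\subset\mathcal C_{j-1}$. So Lemma \ref{diff}, applied on $\mathcal D_j$, expresses the $j$th term through the coefficients $\theta_k(\nu;\vartheta,0)$ of the pole $s_j$.

\emph{Step 2: the phases.}
Let $u_j$ be the value of $u$ at the vertex of $\mathcal D_j$, and let $\chi_j=\int_{\Gamma_j}f_0\,\dd u$. On $\Gamma_j$ we have $|f_0|\le C|s-s_j|^{-2}$. So the $\chi_j$ are uniformly bounded, and each has a limit as $\nu\to0$, by Lemma \ref{exist}(iii) and dominated convergence.

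To compute $\chi$ at a point of the disc, we descend along $\Gamma_j$ to infinity and return along a parallel ray in $\mathcal W$. By \eqref{xfar}, the return contributes $O(\eps)$. Therefore, on the disc,
\begin{equation}\label{psi}
 f=O(\eps^2),\qquad\psi=s-t-u_j+\chi_j+O(\eps).
\end{equation}

To compute $u_j$, we integrate $U^{-1}=1+O(x)$ along a segment in $\mathcal W$ from $0$ to the point $\Gamma_j\cap\Gamma_*$, and then up $\Gamma_j$. By \eqref{xbound} and \eqref{xfar},
\begin{equation}\label{rough}
 u_j=s_j+O(\log\eps^{-1})\qquad\text{uniformly in }j.
\end{equation}
For fixed $j$ we have, more precisely,
\begin{equation}\label{fine}
 u_j=s_j+\beta_j\log\eps+e_j+o(1)
\end{equation}
with constants $\beta_j$ and $e_j$. To see this, write $U^{-1}-1=U_1(\nu)x+O(|x|^2+|y|)$. The integral of the last term over the segment is $O(\eps)$. On the rest of the path that term is $O(|s-s_j|^{-2})$, so its integral converges as $\nu\to0$. If $n=3$, the same argument applies to $U_1x$, and $\beta_j=0$. If $n\ge4$, the pole of \eqref{x} is simple. Integrating $U_1x$ in the variable $\eps s$ then gives \eqref{fine}, with $\beta_j$ equal to the residue of $U_1x$ at $\nu=0$.

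\emph{Step 3: the leading terms.}
By Proposition \ref{index}, the poles of a class of infinite index contribute exactly zero to \eqref{tele}. Consider the lowest pole $s_j$ of a class of finite index $k_j$. The lift at its vertex depends continuously on $\nu>0$, so it is one fixed branch. By \eqref{series}, \eqref{psi} and \eqref{fine}, the term of this pole is
\[
 a_j\me^{-2\pi\ii k_j(s-t)}+o(|a_j|),\qquad a_j=\theta_{k_j}\,\me^{2\pi\ii k_j(u_j-\chi_j)},
\]
and $a_j$ has the form \eqref{aj}. Indeed, the lower harmonics vanish exactly, while the higher ones carry an extra exponentially small factor.

By \eqref{rough}, the pole $s_j+2\pi\ii m/\eps$ contributes at most $\eps^{-C}\me^{-4\pi^2m/\eps}|a_j|$. Summing over $m\ge1$, we obtain
\begin{equation}\label{left}
 h^--h_0=\sum_ja_j\me^{-2\pi\ii k_j(s-t)}+o\Bigl(\sum_j|a_j|\Bigr).
\end{equation}

\emph{Step 4: the stable branch.}
We repeat Steps 1--3 with all paths reflected in the imaginary axis. This replaces $\vartheta$ by $\pi-\vartheta$ and $\mathcal W$ by $-\mathcal W$, and it exchanges left and right. If $h_0'$ is the solution on the reflection of $\mathcal C_0$, we get
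\begin{equation}\label{right}
 h_0'-h^+=\sum_ja_j'\me^{-2\pi\ii k_j(s-t)}+o\Bigl(\sum_j|a_j'|\Bigr).
\end{equation}
By Proposition \ref{index}, the indices and the orders $m_*$ are the same as before. The residues $\beta_j$ are also the same. Hence $a_j'=O(|a_j|)$.

Complex conjugation maps a line of direction $\vartheta$ through the disc to a line of direction $\pi-\vartheta$. So on the disc the involution $F(s,t)\mapsto\overline{F(\bar s,t)}$ maps $h_0$ to $h_0'$, and it fixes $h^-$. We apply it to \eqref{left} and add \eqref{right}:
\[
 h^--h^+=\sum_j\bigl(a_j'\me^{-2\pi\ii k_j(s-t)}+\bar a_j\me^{2\pi\ii k_j(s-t)}\bigr)+o\Bigl(\sum_j|a_j|\Bigr).
\]
The left side is real at $s=0$. Comparing its Fourier coefficients in $t$, we find that $\sum_{k_j=k}(a_j'-a_j)=o(\sum_j|a_j|)$ for each $k$. This proves \eqref{split}.

If all indices are infinite, every term of \eqref{tele} and of its reflection vanishes. Then $h^-=h_0$, hence $h^-=h_0'$ by conjugation, and $h_0'=h^+$.
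\end{proof}

\subsection{The homoclinic invariant}

\begin{lemma}\label{omega}
Suppose that, as $\nu\to0$ in some set,
\[
 (h^--h^+)(s,0)=A\me^{-2\pi\ii ks}+\bar A\me^{2\pi\ii ks}+o(|A|)
\]
on $|s|\le3$, with $A=A(\nu)\ne0$. Then for small $\nu$ in that set there are exactly $2k$ primary homoclinic orbits, and $\Omega=\pm4\pi k|A|(1+o(1))$.
\end{lemma}

\begin{proof}
By Cauchy's estimates the formula can be differentiated on $[-2,2]$. The zeros there are simple, with spacing $1/(2k)+o(1)$, and the derivative at a zero is $\pm4\pi k|A|(1+o(1))$. The map $G_\mu$ acts on the graphs by $s\mapsto s+1+O(\eps)$, so it advances each zero by $2k$ places. On the graphs, $(x,y)$ is within $O(|x|^7)$ of its value at $\gamma(s)$. Hence distinct zeros give points that are distinct modulo $\Rot$, and there are exactly $2k$ orbits.

Write $\dot W^-=v\,\partial_u$, where $u$ is used as the coordinate on the graph of $h^-$. As $s\to-\infty$, the graph and its derivative differ from those of $\gamma$ by $O(|x|^7)$, while the distance to the saddle is of order $|x|$. Both $\dot W^-$ and $\partial_u\gamma$ are asymptotic to $\eps$ times the displacement from the saddle. So $v\to1$.

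The flow transports $\dot W^-$, and along an orbit
\[
 \frac{\dd}{\dd t}\log v=\partial_u\bigl[\partial_p\cN(s,h^-(s,t),t)\bigr]=O(x^2).
\]
By \eqref{xfar}, $v=1+O(\eps)$ on $[-2,2]$. The same holds for $\dot W^+$. Since $\omega=\dd u\wedge\dd p$, we conclude that $\Omega=(1+O(\eps))\,\partial_s(h^--h^+)$ at each zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If all indices are infinite, Proposition \ref{sum} gives (a). Suppose that some index is finite. For $n=3$ the sum \eqref{split} has one term, and Lemma \ref{omega} gives (b).

Let $n\ge5$. The same two classes occur for both separatrices. If only one index is finite, we argue as for $n=3$. If both are finite, then \eqref{poles} and \eqref{aj} give
\[
 \log\Bigl|\frac{a_2}{a_1}\Bigr|=\frac{2\pi}{\eps}\Bigl(\frac\pi2(k_1-3k_2)\pm(k_1+k_2)\arcsin\sigma\Bigr)+O(\log\eps^{-1}).
\]
By \eqref{sigma}, $\sigma\to0$ and $\sigma/\eps\sim1/(2|\mu|)$. So the right side tends to $+\infty$ or to $-\infty$, whether or not $k_1=3k_2$. One term of \eqref{split} dominates, and Lemma \ref{omega} gives (b).
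\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Some index is finite. Consider first an island chain. If $k_1\le k_2$, the first term of \eqref{split} dominates, because $\alpha(0)<\pi$. The two classes exchange roles when we pass from the inner to the outer separatrix, so this happens for at least one of them. If $k_1>k_2$, the terms have different harmonics and cannot cancel, so $h^-\not\equiv h^+$.

Consider now the polygon. If $k_1\ne k_2$, one term dominates. Let $k_1=k_2=k$ and fix $\eta>0$. Lemma \ref{omega} applies on the set where $|a_1+a_2|\ge\eta(|a_1|+|a_2|)$. Outside this set, $\arg(a_1/a_2)$ is within $O(\eta)$ of $\pi$ modulo $2\pi$. On the other hand,
\[
 \arg(a_1/a_2)=4\pi k\varkappa/\eps+\mathrm{const}\cdot\log\eps+\mathrm{const}+o(1).
\]
The derivative of the explicit part with respect to $1/|\mu|$ has a non-zero limit. So the exceptional set has upper density $O(\eta)$ at $\mu=0$. Since $\eta$ is arbitrary, the theorem follows.
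\end{proof}

\section{Non-vanishing of the splitting}\label{s6}

\subsection{Generic maps}

Let $K^0$ be a prepared suspension of $g_0$, and fix a sign of $\mu$ and a separatrix. For each pole in \eqref{poles} we define the \emph{Stokes constant}
\[
 \mathsf C_j(K^0)=\theta_1\,\me^{2\pi\ii(e_j-\chi_j)}\big|_{\nu=0}.
\]
It does not depend on the unfolding. Indeed, $\theta_1$ and $\chi_j$ are computed from $K^0$ on fixed paths in $|\tau|>\Lambda$, and $e_j$ is computed from the average of $K^0$. For the same reason, and by Lemma \ref{exist}(iii), $\mathsf C_j$ depends analytically on parameters in $K^0$. One value of $\Lambda$ serves for a neighbourhood of any compact set of parameters.

If $\mathsf C_j\ne0$, then $k_j=1$, $C_j=\mathsf C_j$ and $r_j=2\pi\ii\beta_j$ in \eqref{aj}. We put
\[
 \mathsf P=\mathsf C_1\quad(n=3),\qquad \mathsf P=\mathsf C_1\mathsf C_2\bigl(|\mathsf C_1|^2-|\mathsf C_2|^2\bigr)\quad(n\ge4).
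\]

\begin{lemma}\label{melnikov}
Let $H$ be the average of $K^0$. There is a real symmetric function $R'=O(|Z|^{2N+1})$ of zero mean such that $\mathsf P(H+\kappa R')\ne0$ for all small real $\kappa\ne0$.
\end{lemma}

\begin{proof}
Choose a positive integer $l'$ with $ll'\equiv1\pmod n$. Let
\[
 R'=F\me^{2\pi\ii t}+\text{complex conjugate},\qquad F=z^{l'}\phi(x,y),
\]
where $\phi$ is a holomorphic germ that vanishes to high order. At $\kappa=0$ the functions $h^l$, $h^r$, $D$ and $\chi$ vanish, and $\partial_\kappa h=T(R'\circ\gamma)$ on each path. By \eqref{T} and \eqref{theta}, $\partial_\kappa\mathsf C_j$ is a non-zero multiple of
\[
 \int\me^{2\pi\ii u}F(\gamma)\,\dd u .
\]
The contour comes from infinity in the upper half-plane, passes below the disc $|\tau|\le\Lambda$, and returns to infinity.

At $\nu=0$ the functions $x$, $y$, $z^n$ and $U$ are holomorphic in $1/\tau$, and $z\ne0$. Hence
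\[
 \me^{2\pi\ii u}z^{l'}\,\dd u=\me^{2\pi\ii\tau}\tau^{\lambda}E(1/\tau)\,\dd\tau
\]
for some $\lambda\in\C$ and some unit $E$.

We can prescribe $\phi$ along the curve to be any convergent series in $1/\tau$ of high order. For $n=3$ this holds because $x$ and $y$ are multiples of $\tau^{-2}$ and $\tau^{-3}$. For $n\ge4$ the curve has two branches $y=\pm\mathrm{const}\cdot x^2$, one for each class, and $x$ is a multiple of $1/\tau$ on each. Functions $\phi_1(x)+y\phi_2(x)$ then realize the two series independently.

We take $\phi=\tau^{-m}/E$ on one branch, with $m$ large, and $\phi=0$ on the other. By Hankel's formula, the integral for the first branch is a non-zero multiple of $1/\Gamma(m-\lambda)\ne0$. For the other branch it is zero. By linearity, the derivatives $\partial_\kappa\mathsf C_j$ can be given arbitrary values. We choose them non-zero and of different moduli.
\end{proof}

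\begin{proof}[Proof of Theorem \ref{generic}]
Let $\mathcal O$ be the set of $S\in\mathcal B$ such that $g^S$ is non-degenerate and has a prepared suspension with $\mathsf P\ne0$. By Section \ref{susp}, a prepared suspension continues analytically to all nearby maps. So $\mathcal O$ is open.

Non-degenerate maps are dense. Let $g^S$ be one of them, with prepared suspension $H+R$, and put
\[
 K_\kappa=H+\kappa_1R+\kappa_2R' .
\]
The function $\mathsf P(K_\kappa)$ is real analytic near $[0,1]\times\{0\}$. By Lemma \ref{melnikov} it is not identically zero. Hence it is non-zero at points $\kappa$ arbitrarily close to $(1,0)$.

In the original coordinates, $K_\kappa$ suspends a map $g^{S_\kappa}$, and $S_\kappa\to S$ uniformly on some small ball as $\kappa\to(1,0)$. Continuing the suspension $K_\kappa$ to nearby maps gives a real analytic function $\mathsf P_\kappa(S')$. It is defined for all $S'$ in a convex neighbourhood of $S$, independent of $\kappa$, in the supremum norm of a smaller ball.

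Fix $\kappa$ such that $S_\kappa$ lies in this neighbourhood and $\mathsf P_\kappa(S_\kappa)\ne0$. A Taylor polynomial $S'$ of $S_\kappa$ of high degree has the same two properties, and $S'\in\mathcal B$. By analyticity, $\mathsf P_\kappa(S+\eta(S'-S))\ne0$ for all small $\eta\ne0$. Thus $\mathcal O$ is dense. We intersect the finitely many sets $\mathcal O$ that correspond to the signs of $\mu$ and to the separatrices.

For $S$ in the intersection, all indices equal $1$. For $n=3$ and for island chains, the first term of \eqref{split} dominates, and Lemma \ref{omega} gives \eqref{formula}. Formula \eqref{ratio} follows from $2\pi(\alpha_{\rm in}-\alpha_{\rm out})/\eps\sim2\pi/|\mu|$.

For the polygon of order four, the residues of \eqref{x} are real, and so are the $\beta_j$. Hence $|a_j|=(|\mathsf C_j|+o(1))\me^{-2\pi^2/\eps}$ with $|\mathsf C_1|\ne|\mathsf C_2|$. Lemma \ref{omega} applies with $A=a_1+a_2$ and gives the stated formula.
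\end{proof}

\subsection{Automorphisms of \texorpdfstring{$\C^2$}{C2} and the H\'enon map}

\begin{proof}[Proof of Corollary \ref{entire}]
Ushiki's theorem \cite{Ush} states that if a diffeomorphism of $\R^2$ extends to a holomorphic automorphism of $\C^2$, then no unstable branch of a hyperbolic fixed point coincides with a stable branch of a hyperbolic fixed point. Applied to $G_\mu$, it excludes (a).

It remains to check that the resonances of the H\'enon map are non-degenerate. Its orbits satisfy $q_{j+1}+q_{j-1}-2c\,q_j=q_j^2$, where $c=\cos2\pi\rho$. For $n\ge5$, eliminating the quadratic terms shows that $a$ is a non-zero multiple of
\[
 \frac{4c+1}{(1-c)(2c+1)} .
\]
As $2c$ is an algebraic integer, $c\ne-1/4$, and so $a\ne0$.

Suppose that $b=0$, and let $\lambda=\me^{2\pi\ii l/n}$. In normal form coordinates, the line $w=0$ is then invariant modulo $z^n$, with linear dynamics. Hence there is a polynomial $q(z)=\sum_{j\ge1}b_jz^j$ with $b_1=1$ such that
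\[
 q(\lambda z)+q(z/\lambda)-(\lambda+\lambda^{-1})q(z)=q(z)^2+O(z^n).
\]
Equivalently,
\[
 (\lambda^j+\lambda^{-j}-\lambda-\lambda^{-1})\,b_j=\sum_{m=1}^{j-1}b_mb_{j-m},\qquad2\le j\le n-1 .
\]
These equations determine $b_2,\dots,b_{n-2}\in\mathbb Q(\lambda)$, and the last one says that $\sum_mb_mb_{n-1-m}=0$.

Applying a Galois automorphism, we may assume that $\lambda=\me^{2\pi\ii/n}$. The factors on the left are then negative for $2\le j\le n-2$, so $(-1)^{j-1}b_j>0$ by induction. All terms of the last sum have the same sign, which is a contradiction. Thus $b\ne0$, and Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Arn} V.~I. Arnold, \emph{Mathematical Methods of Classical Mechanics}, Springer, 1978.
\bibitem{AKN} V.~I. Arnold, V.~V. Kozlov, A.~I. Neishtadt, \emph{Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed., Springer, 2006.
\bibitem{BGM} I. Baldom\'a, D. Gil-Rams, P. Mart\'in, Splitting of separatrices in generalized standard maps, arXiv:2611.19842.
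\bibitem{CR} C. Christopher, C. Rousseau, The moduli space of germs of generic families of analytic diffeomorphisms unfolding a parabolic fixed point, arXiv:0809.2167.
\bibitem{FS} E. Fontich, C. Sim\'o, The splitting of separatrices for analytic diffeomorphisms, \emph{Ergodic Theory Dynam. Systems} 10 (1990), 295--318.
\bibitem{GG} D. Gaidashev, M. Gonchenko, Exponentially small splitting of separatrices near a period-doubling bifurcation in area-preserving maps, arXiv:1702.01651.
\bibitem{Gai} J.~P. Gaiv\~ao, Analytic invariants for the $1:-1$ resonance, arXiv:1105.1349.
\bibitem{Gel99} V. Gelfreich, A proof of the exponentially small transversality of the separatrices for the standard map, \emph{Comm. Math. Phys.} 201 (1999), 155--216.
\bibitem{Gel02} V. Gelfreich, Near strongly resonant periodic orbits in a Hamiltonian system, \emph{Proc. Natl. Acad. Sci. USA} 99 (2002), 13975--13979.
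\bibitem{GB} V. Gelfreich, N. Br\"annstr\"om, Asymptotic series for the splitting of separatrices near a Hamiltonian bifurcation, arXiv:0806.2403.
\bibitem{GS} V. Gelfreich, D. Sauzin, Borel summation and splitting of separatrices for the H\'enon map, \emph{Ann. Inst. Fourier} 51 (2001), 513--567.
\bibitem{Laz} V.~F. Lazutkin, Splitting of separatrices for the Chirikov standard map, VINITI 6372/84, 1984.
\bibitem{LR} M. Loday-Richaud, \emph{Divergent Series, Summability and Resurgence II}, Lecture Notes in Math. 2154, Springer, 2016.
\bibitem{Mou} G. Moutsinas, Splitting of separatrices in a family of area-preserving maps that unfolds a fixed point at the resonance of order three, arXiv:1612.04752.
\bibitem{Rib} J. Rib\'on, Multisummability of unfoldings of tangent to the identity diffeomorphisms, arXiv:1009.3518.
\bibitem{Sau} D. Sauzin, A new method for measuring the splitting of invariant manifolds, \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001), 159--221.
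\bibitem{SV} C. Sim\'o, A. Vieiro, Resonant zones, inner and outer splittings in generic and low order resonances of area preserving maps, \emph{Nonlinearity} 22 (2009), 1191--1245.
\bibitem{Ush} S. Ushiki, Sur les liaisons-cols des syst\`emes dynamiques analytiques, \emph{C. R. Acad. Sci. Paris} 291 (1980), 447--449.
\bibitem{Zeh} E. Zehnder, Homoclinic points near elliptic fixed points, \emph{Comm. Pure Appl. Math.} 26 (1973), 131--182.
\end{thebibliography}

\end{document}
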